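\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\ep{\varepsilon}
\def\vphi{\varphi}
\def\Kah{\mathcal{K}}
\def\Tah{\mathcal{T}}
\def\Hah{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\title[Long-range segregation and optimal partitions]{Regularity of the free boundary in long-range competition-diffusion systems and optimal partition problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free boundaries between phases which are forced to stay at a fixed distance $r>0$ from each other. We prove that, in every dimension $N$, they are $C^\infty$ hypersurfaces, apart from cusps and from a set of Hausdorff dimension strictly smaller than $N-1$. This holds for the limits as $\beta\to+\infty$ of the system
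$$
\Delta u_i=\beta u_i\sum_{j\neq i}\int_{B_r(x)}u_j,\qquad i=1,\ldots,m,
$$
and for the optimal partition problem
$$
\inf\Big\{\sum_{i=1}^m\lambda_{k_i}(D_i):\ D_i\subset\Omega\text{ open},\ \dist(D_i,D_j)\geq r\ \ \forall i\neq j\Big\}
$$
with eigenvalues of any order. In both cases the free boundary condition is treated as an optimal transport problem between the two sides of the gap.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$ be a bounded domain, $N\geq2$, and fix $m\geq 2$ and $r>0$. We consider two problems in which $m$ phases repel each other up to distance $r$. The first is the limit as $\beta\to+\infty$ of the competition-diffusion system
\begin{equation}\label{eq:system}
\Delta u_i=\beta u_i\sum_{j\neq i}\int_{B_r(x)}u_j(y)\,dy\quad\text{in }\Omega,\qquad u_i\geq0,\qquad i=1,\ldots,m,
\end{equation}
where the $u_j$ are prescribed outside $\Omega$. The second is, for $k_1,\ldots,k_m\in\N$, the optimal partition problem
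\begin{equation}\label{eq:partition}
\inf\Big\{\sum_{i=1}^m\lambda_{k_i}(D_i):\ D_i\subset\Omega\text{ open and nonempty},\ \dist(D_i,D_j)\geq r\ \ \forall i\neq j\Big\}.
\end{equation}
Here $\lambda_k$ is the $k$-th Dirichlet eigenvalue of $-\Delta$, counted with multiplicity. Our aim is to prove that the resulting free boundaries are smooth outside a small set.

In both problems, the $i$-th phase is described by a function $U_i$, possibly vector valued, which lives on an open set $\omega_i$. Its free boundary is $\Gamma_i=\Omega\cap\partial\omega_i$. We call $x\in\Gamma_i$ a \emph{cusp} if $\omega_i$ has Lebesgue density zero at $x$. We call $x$ \emph{regular with exponent $p$} if, for some $j\neq i$, the following holds. Near $x$ the set $\omega_i$ is a $C^\infty$ domain, with exterior normal $\nu$. The map $z\mapsto z+r\nu(z)$ is a diffeomorphism from a neighborhood of $x$ in $\Gamma_i$ onto a smooth, relatively open piece of $\Gamma_j$. On this neighborhood,
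\begin{equation}\label{eq:law}
|\nabla U_i(z)|^p=|\nabla U_j(z+r\nu(z))|^p\prod_{l=1}^{N-1}\big(1+r\chi_l(z)\big)>0,
\end{equation}
where the principal curvatures $\chi_l$ are the eigenvalues of $D\nu$. Regular points form a relatively open subset of $\Gamma_i$.

Our first result concerns the system.

\begin{thm}\label{thm:main1}
Let $u_\beta$ be solutions of \eqref{eq:system}, bounded in $L^\infty(\Omega)$, which converge in $L^1_{\rm loc}(\Omega)$ to $u$ along a sequence $\beta\to+\infty$. In the set $\{x\in\Omega:\dist(x,\partial\Omega)>2r\}$, each $U_i=u_i$ is locally Lipschitz, and every point of $\partial\{u_i>0\}$ is either a cusp or regular with exponent $1$, except for a set of Hausdorff dimension at most
$$
N-1-\frac1{20(N-1)}.
$$
\end{thm}

The $u_{i,\beta}$ are subharmonic, so convergent sequences always exist. System \eqref{eq:system} was introduced by Caffarelli, Patrizi and Quitalo \cite{CPQ}. They proved that the limits are Lipschitz and that their supports have finite perimeter and satisfy an exterior ball condition. In the plane, under further assumptions, they showed that the free boundary is made of $C^1$ arcs, and they found the free boundary condition assuming more regularity. Chuah and Torres \cite{CT} have recently studied the structure of the free boundary in higher dimension by means of densities and asymptotic cones.

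Let us turn to \eqref{eq:partition}. For $r=0$, Tavares and Terracini \cite{TT} obtained a regular optimal partition as a limit of competition-diffusion systems when $k_i\leq2$. Arbitrary $k_i$ were treated by Ramos, Tavares and Terracini \cite{RTT}. These works rest on Almgren's monotonicity formula and on the equality of the two gradients at an interface \cite{CL,TT2}, and neither tool is available when $r>0$. For $r>0$ and $k_1=\ldots=k_m=1$, Soave, Tavares, Terracini and Zilio \cite{STTZ} proved existence, Lipschitz continuity and finiteness of the perimeter; see also \cite{STZ}. They identified the condition \eqref{eq:law} with $p=2$ for smooth free boundaries, and left the regularity as an open problem.

We say that a partition is \emph{saturated} if
$$
D_i=\Big\{x\in\Omega:\ \dist\Big(x,\bigcup_{j\neq i}D_j\Big)>r\Big\}\qquad\forall i.
$$

\begin{thm}\label{thm:main2}
Suppose that $\R^N\setminus\Omega$ is a union of closed balls of a fixed radius, and that the class in \eqref{eq:partition} is nonempty. Then \eqref{eq:partition} has solutions, and each of them is contained in a saturated solution. For every saturated solution $(D_1,\ldots,D_m)$ there are vectors $U_i$ of eigenfunctions associated with $\lambda_{k_i}(D_i)$, with $\int|U_i|^2=1$, having the following property. Let $\omega_i$ be the union of the components of $D_i$ on which $U_i\not\equiv0$. Then, outside a set of Hausdorff dimension at most $N-1-\ep$, where $\ep=\ep(N)>0$, every $x\in\Gamma_i$ satisfies one of the following:
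\begin{itemize}
\item[$(i)$] $x$ is regular with exponent $2$;
\item[$(ii)$] $x$ is a cusp;
\item[$(iii)$] the point of $\bigcup_{j\neq i}\overline D_j$ nearest to $x$ lies on $\partial\Omega$.
\end{itemize}
If $\Omega$ is convex, $(iii)$ can be omitted. If $k_i=1$, one can take for $U_i$ any normalized nonnegative first eigenfunction, and $\ep=1/(20(N-1))$ for this phase.
\end{thm}

The assumption on $\Omega$ holds for convex domains and for domains of class $C^{1,1}$. Cusps do not belong to the measure-theoretic boundary. Hence, when $\Omega$ is convex, $\Gamma_i$ is smooth almost everywhere with respect to the perimeter measure. To our knowledge, no regularity beyond $C^1$ was known in either problem, even for $N=2$, and \eqref{eq:partition} had not been studied for $k_i\geq2$.

The starting point of the proofs is that \eqref{eq:law} has a weak form which requires no regularity. There is a measure on the pairs of points at distance $r$ whose marginals are the boundary fluxes of the phases. The distance constraint makes this measure an optimal transport plan for the cost $-\sqrt{r^2-|\xi-\eta|^2}$, and the two free boundaries are the graphs of its potentials.

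The regularity theory of optimal transport does not apply directly, because the densities depend on the unknown boundaries and are not known to be continuous or bounded below. We improve the flatness of the boundaries and the uniformity of the densities together, one scale at a time. The use of affine rescalings and compactness follows Caffarelli \cite{Ca} and De Philippis and Figalli \cite{DPF}. We start the iteration from a pointwise $C^{1,\alpha}$ bound on one side only, and this is what gives a bound on the dimension. Estimating a singular set through the mass of the Laplacian of a convex function is an idea used by Mooney \cite{Mo}. Optimality conditions involving a vector of eigenfunctions appear in \cite{RTT}.

The paper is organized as follows. In Section \ref{sec:general} we prove a regularity theorem for a general class of configurations. In Sections \ref{sec:system} and \ref{sec:partition} we check that the two problems belong to this class. By scaling, we assume from now on that $r=1$.

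\section{Regularity for general long-range configurations}\label{sec:general}

Put
$$
n=N-1,\qquad\kappa=\frac1{10},\qquad\kappa_0=\frac{\kappa}{2n}.
$$
We write points as $z=(\xi,z_N)\in\R^n\times\R$, denote balls of $\R^n$ by $B'_t$, and set $t^\pm=\max\{\pm t,0\}$. For a vector field $X$, let
$$
\Tah_\lambda(U;X)=\int\Big(2\sum_{a,b}(\partial_aU\cdot\partial_bU)\,\partial_aX_b-\big(|\nabla U|^2-\lambda|U|^2\big)\dive X\Big)\,dx .
$$

Let $\Omega$ be open and let $S_1,\ldots,S_m\subset\R^N$ be closed sets at mutual distance at least $1$. Define $E_i=\bigcup_{j\neq i}S_j$ and
$$
D_i=\{x\in\Omega:\dist(x,E_i)>1\},\qquad\Kah=\bigcup_i\{(x,y)\in S_i\times E_i:|x-y|=1\}.
$$
If $(x,y)\in\Kah$, we say that $y$ is a \emph{partner} of $x$. By compactness, the partners of points close to $x$ are close to the set of partners of $x$. We call $z$ \emph{pinched} for $S_i$ if there are a unit vector $e$ and a constant $C$ such that $|(w-z)\cdot e|\leq C|w-z|^2$ for all $w\in S_i$ near $z$.

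\begin{defin}\label{def:balanced}
Let $U_i:\Omega\to\R^{d_i}$ be locally Lipschitz and $\lambda_i\geq0$. Let $\pi$ be a nonnegative Borel measure on $\Kah$, invariant under $(x,y)\mapsto(y,x)$, and put $\mu_i(A)=\pi((A\cap S_i)\times\R^N)$. These data form a \emph{balanced configuration in $\Omega$ with exponent $p\in\{1,2\}$} if, for every $i$:
\begin{itemize}
\item[(B1)] $U_i=0$ in $\Omega\setminus S_i$, and $-\Delta U_i=\lambda_iU_i$ in $D_i$.
\item[(B2)] $\mu_i(B_s(z))\leq Cs^n$ for small $s$, locally uniformly in $z\in\Omega$. If $z\in\Omega$ is pinched for $S_i$, then $\mu_i(B_s(z))=O(s^{n+1})$.
\item[(B3)] If $p=1$, then $U_i$ is scalar and nonnegative, and $\mu_i=\Delta U_i$ in $\Omega$. If $p=2$, then
$$
\int_{S_i\times\R^N}X(x)\cdot(y-x)\,d\pi(x,y)=\Tah_{\lambda_i}(U_i;X)\qquad\forall X\in C^\infty_c(\Omega;\R^N).
$$
\end{itemize}
\end{defin}

By continuity, $U_i=0$ in $\Omega\setminus D_i$. Let $\omega_i$ be the union of the components of $D_i$ on which $U_i\not\equiv0$, and $\Gamma_i=\Omega\cap\partial\omega_i$. Since $U_i$ is analytic in $D_i$, we have $\overline\omega_i\subset S_i$. Every point of $\Gamma_i$ has a partner. The goal of this section is the following result.

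\begin{thm}\label{thm:general}
Consider a balanced configuration. Outside a set of Hausdorff dimension at most $n-\ep$, where $\ep=\ep(N)>0$, every $x\in\Gamma_i$ is either a cusp or has a unique partner $y$. In the second case, $x$ is regular with exponent $p$ provided that $y\in\Omega$. If $U_i$ is scalar and nonnegative, one can take $\ep=\kappa_0$.
\end{thm}

\subsection{Good points}

\begin{lemma}\label{lem:graph}
Let $x\in\Omega\cap S_i$ have a partner. Then either $D_i$ has density zero at $x$, or, after a rotation, $D_i=\{z_N<f(\xi)\}$ near $x$, with $f$ Lipschitz and semiconcave. In the second case, if $U_i\not\equiv0$ in every neighborhood of $x$, then $\omega_i=\{z_N<f\}$ and $S_i=\{z_N\leq f\}$ near $x$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the compact set of the vectors $y-x$, with $y$ a partner of $x$. The blow-ups of $D_i$ at $x$ lie in $\{z:z\cdot\nu\leq0\ \forall\nu\in\mathcal N\}$. If $0$ belongs to the convex hull of $\mathcal N$, this set is contained in a hyperplane.

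Otherwise we may assume that $\nu_N>0$ on $\mathcal N$. Near $x$, the complement of $D_i$ is the union of the closed unit balls centered at points of $E_i$ close to $x+\mathcal N$. So $f$ is the minimum of a family of lower hemispheres which is bounded in $C^2$. Points above the graph are at distance less than $1$ from $E_i$, and the set below the graph is connected. This gives the last assertion.
\end{proof}

Given $(x,y)\in\Kah$, \emph{adapted coordinates} are orthonormal coordinates in which $x=0$ and $y=e_N$. If $y$ is the only partner of $x$, Lemma \ref{lem:graph} holds in these coordinates, and the Lipschitz constant of $f$ on $B_t'$ tends to $0$ with $t$.

\begin{lemma}\label{lem:expansion}
Let $0<\gamma\leq1/2$ and $0\leq\rho<\rho_0$, and let $U$ be Lipschitz in $B_{\rho_0}$. Suppose that, for every $t\in(\rho,\rho_0]$,
$$
U=0\ \text{ in }B_t\cap\{z_N>Mt^{2-\gamma}\},\qquad-\Delta U=\lambda U\ \text{ in }B_t\cap\{z_N<-Mt^{2-\gamma}\}.
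$$
Then there is a vector $a$ such that $|U-az_N^-|\leq Ct^{2-\gamma}$ in $B_t$ for every $t\in(\rho,\rho_0]$. The constant $C$ depends only on $N,\gamma,\rho_0,M,\lambda$ and $\|U\|_{C^{0,1}}$.
\end{lemma}

\begin{proof}
It is enough to consider small $t$. Let $e(t)=\min_a\|U-az_N^-\|_{L^\infty(B_t)}$, attained at $a_t$, and put $\delta=Mt^{2-\gamma}$. We have $|U|\leq Ct$ in $B_t$, hence $|a_t|\leq C$. We also have $|U|\leq C\delta$ in $B_{t/2}\cap\{z_N\geq-\delta\}$.

Consider $V=U-a_tz_N^-$ in the half ball $B_{t/4}(-\delta e_N)\cap\{z_N<-\delta\}$. There $|V|\leq e(t)$ and $|\Delta V|\leq Ct$, and $|V|\leq C\delta$ on the flat part of the boundary. So $V$ differs by $O(t^{2-\gamma})$ from a harmonic function which vanishes on the flat part. By odd reflection,
$$
e(\theta t)\leq C\theta^2e(t)+Ct^{2-\gamma}
$$
for small $\theta$. Fixing $\theta$ with $C\theta^\gamma\leq1/2$ and iterating gives $e(t)\leq Ct^{2-\gamma}$. Then $|a_t-a_{\theta t}|\leq Ct^{1-\gamma}$, and the result follows by summation.
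\end{proof}

\begin{lemma}\label{lem:blowup}
Let $x_0\in\Omega\cap S_i$ have a unique partner $x_0+e$. Let $z_q\to x_0$ and $s_q\to0$, and suppose that $V_q=s_q^{-1}U_i(z_q+s_q\,\cdot)$ converges locally uniformly to $a(z\cdot e)^-$. Then the measures $A\mapsto s_q^{-n}\mu_i(z_q+s_qA)$ converge weakly to $|a|^p\Hah^n|_{e^\perp}$.
\end{lemma}

\begin{proof}
For $p=1$ this is immediate from (B3). Let $p=2$. Since $U_i$ is Lipschitz and solves its equation where it is not zero,
\begin{equation}\label{eq:caccioppoli}
\Delta|U_i|^2=2|\nabla U_i|^2-2\lambda_i|U_i|^2\qquad\text{in the sense of distributions.}
\end{equation}
The limit satisfies the same identity with $\lambda_i=0$, so $\nabla V_q$ converges strongly in $L^2_{\rm loc}$. Now use (B3) with $X=\zeta((\cdot-z_q)/s_q)\,e$. On the pairs involved, $e\cdot(y-x)\to1$ uniformly. The right-hand side, divided by $s_q^n$, tends to $|a|^2\int_{e^\perp}\zeta$.
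\end{proof}

In adapted coordinates we identify points of $\Gamma_i$ with their projections $\xi$, and $\mu_i$ with its projection. We shall use Lemma \ref{lem:blowup} in the following form. Take adapted coordinates at pairs converging to $(x_0,x_0+e)$, and let $R\to0$, $s=o(R)$ and $a_q\to a$. If $|U_i-a_qz_N^-|+|f|=o(s)$ in $B_{2R}$, then
\begin{equation}\label{eq:cubes}
\mu_i(Q)=(|a|^p+o(1))|Q|\quad\text{uniformly for all cubes $Q\subset B'_R$ of side $s$.}
\end{equation}

\begin{defin}
A point $x\in\Gamma_i$ is \emph{good} if it has a unique partner and, in adapted coordinates, $f(\xi)=o(|\xi|^{2-\kappa_0})$ and $U_i(z)=az_N^-+O(|z|^{2-\kappa_0})$ with $a\neq0$.
\end{defin}

\begin{prop}\label{prop:good}
The points of $\Gamma_i$ which are neither cusps nor good form a set of dimension at most $n-\ep$, with $\ep$ as in Theorem \ref{thm:general}.
\end{prop}

\begin{proof}
By Lemma \ref{lem:graph} we may work on one graph, where $G=C|\xi|^2-f$ is convex. Since $\Delta G$ is a Radon measure, we have $\Delta G(B'_t(\xi_0))=o(t^{n-\kappa_0})$ for all $\xi_0$ outside a set of dimension at most $n-\kappa_0$.

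Fix such a $\xi_0$ and a supporting affine function $\ell$ of $G$ at $\xi_0$. The mean of $G-\ell$ over $\partial B'_t(\xi_0)$ equals $c\int_0^ts^{1-n}\Delta G(B'_s(\xi_0))\,ds=o(t^{2-\kappa_0})$. As $G-\ell$ is nonnegative and convex, it is $o(|\xi-\xi_0|^{2-\kappa_0})$. In particular the graph has a tangent plane at this point, so the partner is unique. Lemma \ref{lem:expansion} gives the expansion of $U_i$.

It remains to check that $a\neq0$. Suppose that some component of $U_i$ is nontrivial and does not change sign near the point. Then $a\neq0$ by Hopf's lemma, because $D_i$ contains $\{z_N<-|\xi|^{2-\kappa_0}\}$ near the origin. This settles the nonnegative case.

In general we use the following theorem of Gallegos \cite{Ga}. There are $\tau,\ep_1>0$, depending only on $d$, with this property: if $v\not\equiv0$ is harmonic in a Lipschitz domain of $\R^d$ and vanishes continuously on a piece of the boundary which is a graph of slope less than $\tau$, then the points of this piece in every neighborhood of which $v$ changes sign form a set of dimension at most $d-1-\ep_1$. Near a point with a unique partner, we apply it with $d=N+1$ to $v(z,t)=e^{\sqrt{\lambda_i}\,t}u(z)$, where $u$ is a nontrivial component of $U_i$. The exceptional set of $v$ is the product of that of $u$ with an interval. So the exceptional set of $u$ has dimension at most $n-\ep_1$.
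\end{proof}

\subsection{The partner of a good point}\label{sub:partner}

Fix a good point $x_0\in\Gamma_i$, with coefficient $a_i\neq0$ and partner $y_0\in S_j$. In this subsection we only assume that (B2) holds for $\mu_j$ near $y_0$. In adapted coordinates put
$$
\vphi(\xi)=1-\sqrt{1-|\xi|^2}-f(\xi),
$$
$$
b(\xi,\eta)=\sqrt{1-|\xi-\eta|^2}-\sqrt{1-|\xi|^2}-\sqrt{1-|\eta|^2}+1 .
$$
The function $\vphi$ is the vertical distance between $\Gamma_i$ and $B_1(y_0)$, so $\vphi\geq0$ and $\vphi(0)=0$. Near the origin,
\begin{equation}\label{eq:b}
|b-\xi\cdot\eta|\leq C|\xi||\eta|(|\xi|+|\eta|)^2,\qquad|\nabla_\xi b-\eta|\leq|\eta|/2 .
\end{equation}
A partner of $(\xi,f(\xi))$ has the form $(\eta,f(\xi)+\sqrt{1-|\xi-\eta|^2})$, and we also call $\eta$ a partner of $\xi$. The unit ball centered at this partner does not meet $D_i$. This means that
\begin{equation}\label{eq:support}
\vphi(\xi')\geq\vphi(\xi)+b(\xi',\eta)-b(\xi,\eta)\qquad\text{for all $\xi'$ in a fixed ball $B'_{\rho_*}$}.
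\end{equation}
Hence all these partners lie on the Lipschitz graph of
\begin{equation}\label{eq:psi}
g(\eta)=\sqrt{1-|\eta|^2}+\psi(\eta),\qquad\psi(\eta)=\sup_{|\xi|<\rho_*}\big(b(\xi,\eta)-\vphi(\xi)\big).
\end{equation}
Taking $\xi'=\xi+t\eta/|\eta|$ in \eqref{eq:support}, we also find that
\begin{equation}\label{eq:partners}
|\eta|\leq\frac2t\sup_{B'_{2t}}\vphi\qquad\text{for every partner $\eta$ of a point of $B'_t$}.
\end{equation}

\begin{lemma}\label{lem:strict}
We have $\vphi(\xi)\geq|\xi|^{2+\kappa}$ for small $|\xi|$.
\end{lemma}

\begin{proof}
Suppose that $\vphi(\bar\xi)\leq h:=R^{2+\kappa}$ along a sequence with $R=|\bar\xi|\to0$. After a rotation, $\bar\xi=Re_1$. Define $\rho$ by $\rho^{2-\kappa_0}=h$. Then $\rho\ll R$ and $\vphi\leq h$ on $B'_\rho$.

By \eqref{eq:partners}, the partners of points of $\overline{B'_R}$ satisfy $|\eta|\leq CR^{1-\kappa_0}$. Since $R^{4-4\kappa_0}=o(h)$, formulas \eqref{eq:b} and \eqref{eq:support} give
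$$
\vphi(\xi')\geq\vphi(\xi)+\eta\cdot(\xi'-\xi)-h\qquad\text{for }\xi,\xi'\in\overline{B'_R}\text{ and $\eta$ a partner of $\xi$}.
$$
Averaging in $\xi'$, we get $\vphi\leq2h$ on the convex hull $K$ of $B'_\rho$ and $\bar\xi$. Therefore $\eta\cdot(\xi'-\xi)\leq3h$ for $\xi,\xi'\in K$.

Write $\xi=(\xi_1,\xi'')$ and let $Q=\{|\xi_1-R/2|<R/8,\ |\xi''|<\rho/16\}$. A point of $Q$ stays in $K$ if it is moved by $R/8$ along $\pm e_1$, or by $\rho/16$ orthogonally to $e_1$. So its partners satisfy $|\eta_1|\leq Ch/R$ and $|\eta''|\leq Ch/\rho$. By the symmetry of $\pi$, by \eqref{eq:psi} and by (B2),
$$
\mu_i(Q)\leq C\,\frac hR\Big(\frac h\rho\Big)^{n-1}.
$$
On the other hand, \eqref{eq:cubes} applies with $s=\rho^{1+\kappa}\gg R^{2-\kappa_0}$, and gives $\mu_i(Q)\geq cR\rho^{n-1}$. Hence $R^2\rho^{2n-2}\leq Ch^n$, that is, $R\leq C\rho^{1-n\kappa_0/2}$. This is impossible, because $\rho=R^{(2+\kappa)/(2-\kappa_0)}$ and $(1-n\kappa_0/2)(2+\kappa)=(1-\kappa/4)(2+\kappa)>2$.
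\end{proof}

Decreasing $\rho_*$, we may assume that Lemma \ref{lem:strict} holds in $B'_{\rho_*}$. Then
\begin{equation}\label{eq:psibound}
0\leq\psi(\eta)\leq\sup_{t\geq 0}\big(2t|\eta|-t^{2+\kappa}\big)=o(|\eta|^{2-\kappa}).
\end{equation}
By Lemma \ref{lem:blowup}, $\mu_i(B'_t)\geq ct^n$. By \eqref{eq:partners}, this mass is sent into $B_{Ct^{1-\kappa_0}}(y_0)$. Thus, for small $s$,
\begin{equation}\label{eq:mass}
\mu_j(B_s(y_0))\geq cs^{n/(1-\kappa_0)}\geq cs^{n+1/2}.
\end{equation}

\begin{lemma}\label{lem:secondball}
If an open ball disjoint from $S_j$ has $y_0$ on its boundary, then its center lies in the direction $x_0-y_0$ from $y_0$.
\end{lemma}

\begin{proof}
Let $\nu$ be the unit vector from $y_0$ towards the center. If $\nu=e_N$, then $y_0$ is pinched for $S_j$, and (B2) contradicts \eqref{eq:mass}.

Suppose that $\nu\neq\pm e_N$, and let $e\in\R^n$ be the direction of its horizontal part. Let $w=(\eta,w_N)$ be a partner of $te$, with $t>0$ small. Then $|\eta|\leq Ct^{1-\kappa_0}$ and $|w_N-1|\leq Ct^{2-2\kappa_0}$. As $w$ is outside the ball, $(w-y_0)\cdot\nu\leq C|w-y_0|^2$. It follows that $\eta\cdot e\leq Ct^{2-2\kappa_0}$. Now \eqref{eq:support} with $\xi'=0$ gives
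$$
\vphi(te)\leq b(te,\eta)\leq Ct^{3-2\kappa_0},
$$
which contradicts Lemma \ref{lem:strict}.
\end{proof}

\begin{lemma}\label{lem:opposite}
Suppose that $y_0\in\Omega$. Then $x_0$ is the only partner of $y_0$. Near $y_0$ we have $\omega_j=\{z_N>g\}$ and
$$
U_j(z)=a_j(z_N-1)^++O(|z-y_0|^{2-\kappa}),\qquad a_j\neq0 .
$$
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{lem:secondball}. By Lemma \ref{lem:graph}, $D_j$ is, near $y_0$, the set above the maximum of the upper unit hemispheres centered at points of $S_i$ close to $x_0$. This maximum is the function $g$ in \eqref{eq:psi}. By \eqref{eq:psibound} and Lemma \ref{lem:expansion}, the expansion holds for some $a_j$.

If $a_j=0$, then $|U_j|\leq Cs^{2-\kappa}$ in $B_s(y_0)$. Testing (B3) with a cut-off function gives $\mu_j(B_s(y_0))\leq Cs^{n+1-\kappa}$; for $p=2$ we take $X=-\zeta e_N$ and use \eqref{eq:caccioppoli}. This contradicts \eqref{eq:mass}. So $a_j\neq0$, and Lemma \ref{lem:graph} gives $\omega_j=D_j$ near $y_0$.
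\end{proof}

\subsection{Improvement of flatness}

From now on $y_0\in\Omega$. For each pair $P\in\Kah$ close to $P_0=(x_0,y_0)$, choose adapted coordinates depending continuously on $P$. In these coordinates $\Gamma_i$ and $\Gamma_j$ are graphs of functions $f$ and $g$ over a fixed ball $B'_{\rho_0}$. We put $\vphi=1-\sqrt{1-|\xi|^2}-f$ and $\psi=g-\sqrt{1-|\eta|^2}$.

These functions depend continuously on $P$, are nonnegative, and vanish at the origin. They satisfy
\begin{equation}\label{eq:duality}
\vphi(\xi)+\psi(\eta)\geq b(\xi,\eta),\qquad\text{with equality exactly for partners.}
\end{equation}
Near the origin, all the partners of a point of one graph lie on the other graph. The roles of $\vphi$ and $\psi$ are symmetric, so \eqref{eq:partners} holds for both. Choose $\rho_0$ so small that, for the pair $P_0$, both functions are at most $\frac12|\cdot|^{2-\kappa}$ in $B'_{\rho_0}$. With $\rho_k=2^{-k}\rho_0$, consider the property
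\begin{equation}\tag{$H_k$}
\vphi,\psi\leq\rho_l^{2-\kappa}\ \text{ in }B'_{\rho_l}\qquad\text{for }l=0,\ldots,k .
\end{equation}

\begin{prop}\label{prop:quadratic}
Let $P_q\to P_0$ and $k_q\to\infty$, and suppose that $P_q$ satisfies $(H_{k_q})$. Put $\rho=\rho_{k_q}$ and $h=\rho^{2-\kappa}$. Along a subsequence there are matrices $L=L_q$ with the following properties. The singular values of $L$ and of $L^*:=hL^{-T}$ lie in $[c\rho,C\rho^{1-\kappa}]$. Moreover
$$
\frac{\vphi(L\xi)}h\to\frac{|\xi|^2}2,\qquad\frac{\psi(L^*\eta)}h\to\frac{|\eta|^2}2\qquad\text{locally uniformly in }\R^n,
$$
and $|a_i|^p|\det L|\big/\big(|a_j|^p|\det L^*|\big)\to1$.
\end{prop}

\begin{proof}
1. \emph{The measures are almost uniform.} Let $R=\rho^{1-2\kappa}$. By $(H_{k_q})$ and Lemma \ref{lem:expansion}, there are vectors $a_q$ such that $|U_i-a_qz_N^-|\leq Ct^{2-\kappa}$ in $B_t$ for $\rho<t\leq\rho_0$. Comparing with the expansion at $x_0$ for a fixed $t$, we get $\limsup_q|a_q-a_i|\leq Ct^{1-\kappa}$. Hence $a_q\to a_i$.

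Since $R^{2-\kappa}=o(\rho^{1+\kappa})$, formula \eqref{eq:cubes} holds in $B'_R$ with $s=\rho^{1+\kappa}$ and $a=a_i$. In the same way it holds for $\mu_j$ with $a=a_j$.

2. \emph{A convex approximation.} Let $R_1=\rho^{1-4\kappa}$. By \eqref{eq:partners}, the partners of points of $B'_R$, on either side, lie in $B'_{R_1}$. On $B'_{R_1}\times B'_{R_1}$ we have $|b-\xi\cdot\eta|\leq CR_1^4=o(h)$. Define the convex function
$$
\hat\vphi(\xi)=\sup_{|\eta|\leq R_1}\big(\xi\cdot\eta-\psi(\eta)\big),\qquad\xi\in\R^n .
$$
It is nonnegative and vanishes at $0$. By \eqref{eq:duality}, $\hat\vphi=\vphi+o(h)$ in $B'_R$, and for partners $\xi,\eta\in B'_{R_1}$,
\begin{equation}\label{eq:almost}
\hat\vphi(\xi')\geq\hat\vphi(\xi)+\eta\cdot(\xi'-\xi)-o(h)\qquad\forall\xi'\in\R^n .
\end{equation}
Moreover, $\hat\vphi\leq2h$ in $B'_\rho$ and $\hat\vphi(\xi)\geq\rho|\xi|-h$. So, for $M\geq1$, the convex set $K_M=\{\hat\vphi\leq Mh\}$ satisfies
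$$
B'_{\rho/2}\subset K_M\subset\overline{B'}_{(M+1)\rho^{1-\kappa}} .
$$

3. \emph{The sets $K_M$ grow in every direction.} Fix $M\geq1$. By John's lemma there are a matrix $L$ and a point $z$ such that
$$
B'_1(z)\subset K:=L^{-1}K_M\subset\overline{B'_n(z)}.
$$
The singular values of $L$ and of $MhL^{-T}$ lie in $[c_M\rho,C_M\rho^{1-\kappa}]$. We replace $\xi$ by $L\xi$ and $\eta$ by $MhL^{-T}\eta$, and put $F=\hat\vphi(L\,\cdot)/(Mh)$. In the new variables, bounded sets come from subsets of $B'_R$, and the cubes of Step 1 have diameter $o(1)$. Therefore
$$
\frac{\mu_i}{\alpha}\rightharpoonup d\xi,\qquad\frac{\mu_j}{\alpha'}\rightharpoonup d\eta,\qquad\text{where }\alpha=|a_i|^p|\det L|,\quad\alpha'=|a_j|^p|\det(MhL^{-T})| .
$$
By \eqref{eq:almost}, the partners of points of $B'_{1/2}(z)$ lie in $B'_3$. Hence $\alpha\leq C\alpha'$, with $C=C(n)$.

Let $F(\xi_0)\leq1/2$, and suppose that $\dist(\xi_0,\partial K)\leq\delta$. Then $K\subset\{(\xi-\xi_0)\cdot e\leq\delta\}$ for some unit vector $e$. Let $W$ be the convex hull of $B'_{1/(8n)}$ and $e/(4\delta)$. If $\eta\in W$, the convex function $\xi\mapsto F(\xi)-\eta\cdot(\xi-\xi_0)$ is at most $1/2$ at $\xi_0$. It is at least $3/4$ on $\partial K$, and so also outside $K$. By \eqref{eq:almost}, the partners of $\eta$ lie in $K$. Hence $\alpha'|W|\leq C\alpha\leq C\alpha'$.

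Since $|W|\geq c/\delta$, this is impossible for large $q$ if $\delta=\delta(n)$ is small. So $\{F\leq1/2\}$ is at distance at least $\delta$ from $\partial K$. As $K\subset\overline{B'}_{2n}$, we conclude that
\begin{equation}\label{eq:growth}
\Big(1+\frac\delta{2n}\Big)K_{M/2}\subset K_M\qquad\text{for large }q .
\end{equation}
Taking $\xi_0=0$ shows that $B'_\delta\subset K$. The same argument with $W=B'_{1/(8n)}$ gives $\alpha'\leq C\alpha$.

4. \emph{The limit.} Now let $L$, $F$, $\alpha$, $\alpha'$ correspond to $M=1$. By \eqref{eq:growth} with $M=2,4,8,\ldots$, the functions $F$ are locally uniformly bounded in $\R^n$. Along a subsequence they converge locally uniformly to a convex function $F_\infty\geq0$ with $F_\infty(0)=0$, and $\alpha/\alpha'\to\Lambda\in(0,\infty)$.

Let $Q$ be a closed cube. By \eqref{eq:almost}, the partners of points of $Q$ eventually lie in any given neighborhood of the compact set $\partial F_\infty(Q)$. So $\Lambda|Q|\leq|\partial F_\infty(Q)|$.

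Conversely, for almost every $\eta\in\partial F_\infty({\rm int}\,Q)$, the function $F_\infty(\xi)-\xi\cdot\eta$ has a unique minimum point, and this point lies in ${\rm int}\,Q$. Take a compact set of such $\eta$. By \eqref{eq:almost} and convexity, the partners of all points in a small neighborhood of this set eventually lie in $Q$. So $|\partial F_\infty({\rm int}\,Q)|\leq\Lambda|Q|$.

Thus $\det D^2F_\infty=\Lambda$ in $\R^n$ in the sense of Alexandrov. By the theorem of J\"orgens, Calabi and Pogorelov, every entire convex Alexandrov solution of this equation is a quadratic polynomial (see \cite{Fi}). Multiplying $L$ by a fixed matrix, we may assume that $F_\infty=|\xi|^2/2$, and then $\Lambda=1$. Finally, if $\eta$ is bounded, \eqref{eq:almost} shows that its partners are $\eta+o(1)$. The convergence of $\psi$ then follows from \eqref{eq:duality}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

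We need the following result of De Philippis and Figalli \cite[Theorems 4.3 and 5.3]{DPF}. Given a cost $c$, a function $v$ is $c$-convex if it is a supremum of functions $-c(\cdot,\eta)+{\rm const}$. The associated map $T$ sends $\xi$ to the $\eta$ which attains the supremum.

\begin{thm}\label{thm:DPF}
For $0<\sigma<1$ there is $\delta>0$ with the following property. Let $A_1,A_2$ be closed sets with $B'_{1/3}\subset A_l\subset B'_3$. Let $\varrho_l$ be densities on $A_l$ which are of class $C^{0,\sigma}$ in $B'_{1/3}$. Let $c$ be smooth, and let $v$ be a $c$-convex function whose map $T$ sends $A_1$ into $B_3'$ and pushes $\varrho_1$ forward to $\varrho_2$. If
$$
\sum_{l=1}^2\|\varrho_l-1\|_{L^\infty(A_l)}+\|c+\xi\cdot\eta\|_{C^2(B'_3\times B'_3)}+\big\|v-|\xi|^2/2\big\|_{L^\infty(B'_3)}\leq\delta,
$$
then $v$ is of class $C^{2,\sigma}$ near the origin.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:general}]
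By Proposition \ref{prop:good}, it is enough to show that a good point $x_0$ with partner $y_0\in\Omega$ is regular.

1. We claim that $(H_k)$ implies $(H_{k+1})$ for all $k\geq k_0$ and all $P$ close to $P_0$, if $k_0$ is large. Otherwise we apply Proposition \ref{prop:quadratic} to a sequence of counterexamples. The sets $L^{-1}B'_\rho$ are bounded, so $\vphi(\xi)=\frac h2|L^{-1}\xi|^2+o(h)$ in $B'_\rho$. Hence
$$
\sup_{B'_{\rho/2}}\vphi\leq\frac14\sup_{B'_\rho}\vphi+o(h)<2^{\kappa-2}h=(\rho/2)^{2-\kappa}.
$$
The same holds for $\psi$, which is a contradiction.

The pair $P_0$ satisfies $(H_{k_0})$ with strict inequalities. So all pairs close to $P_0$ satisfy $(H_{k_0})$, and hence $(H_k)$ for every $k$. Every point of $\Gamma_i$ near $x_0$, and every point of $\Gamma_j$ near $y_0$, belongs to such a pair. Therefore $\Gamma_i$ and $\Gamma_j$ are of class $C^{1,1-\kappa}$ there. In particular partners are unique, and the map $T$ which sends a point to its partner is a local homeomorphism.

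2. By the boundary Schauder estimates, $U_i$ and $U_j$ are of class $C^{1,1-\kappa}$ up to $\Gamma_i$ and $\Gamma_j$. Their gradients do not vanish near $x_0$ and $y_0$. Lemma \ref{lem:blowup} and (B2) give $\mu_i=|\nabla U_i|^p\Hah^n|_{\Gamma_i}$ and $\mu_j=|\nabla U_j|^p\Hah^n|_{\Gamma_j}$ there. In the variables $\xi$ and $\eta$, these measures have positive H\"older continuous densities, and $T$ pushes the first forward to the second.

Apply Proposition \ref{prop:quadratic} with $P_q=P_0$, and rescale by $L$ and $L^*$. The cost $c=-b(L\xi,L^*\eta)/h$ tends to $-\xi\cdot\eta$ in $C^2_{\rm loc}$, because $\rho^{4(1-\kappa)}=o(h)$. The potential $\vphi(L\,\cdot)/h$ is $c$-convex by \eqref{eq:duality}, and tends to $|\xi|^2/2$. The map $T$ tends to the identity. After division by the same constant, both densities tend to $1$ locally uniformly. So Theorem \ref{thm:DPF} applies with $A_1=\overline{B'_1}$ and $A_2=T(A_1)$, and $\Gamma_i$ is of class $C^{2,\sigma}$ near $x_0$, with $\sigma=1-\kappa$.

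3. The map $T(z)=z+\nu(z)$ is now of class $C^{1,\sigma}$, and its Jacobian is $|\prod_l(1+\chi_l)|$. The exterior ball condition gives $1+\chi_l\geq0$, and the change of variables formula gives \eqref{eq:law}. In particular $1+\chi_l>0$ for all $l$. So $T$ is a local diffeomorphism, and \eqref{eq:law} is a uniformly elliptic equation for $f$, of Monge--Amp\`ere type. The normal to $\Gamma_j$ is $-\nu\circ T^{-1}$, so $\Gamma_j$ is as regular as $\Gamma_i$.

If both surfaces are of class $C^{l,\sigma}$ with $l\geq2$, then $|\nabla U_i|^p/|\nabla U_j\circ T|^p$ is of class $C^{l-1,\sigma}$. Schauder's estimates for \eqref{eq:law} then give $f\in C^{l+1,\sigma}$. By induction, both surfaces are $C^\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:main1}}\label{sec:system}

In this section and the next we use a standard barrier estimate. Let $D$ be open and $0<s\leq1$. Suppose that $-\Delta u=\lambda u$ in $D\cap B_{2s}(z)$ and $\Delta|u|\geq-\lambda|u|$ in $B_{2s}(z)$. Suppose also that every point of $B_{2s}(z)\setminus D$ lies in the closure of a ball of fixed radius in which $u=0$. Comparison with radial functions gives, if $z\in\partial D$,
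\begin{equation}\label{eq:barrier}
|u|\leq\frac Cs\,\|u\|_{L^\infty(B_{2s}(z))}\dist(\cdot,\R^N\setminus D)\qquad\text{in }B_s(z).
\end{equation}
Together with the interior gradient estimates, this shows that $u$ is locally Lipschitz.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $\Omega_1=\{x\in\Omega:\dist(x,\partial\Omega)>1\}$. For $i\neq j$, consider the measures
$$
\pi^{ij}_\beta=\beta\,u_{i,\beta}(x)\,u_{j,\beta}(y)\,\mathbf 1_{\{|x-y|<1\}}\,dx\,dy\qquad\text{on }\Omega\times\Omega .
$$
The first marginal of $\sum_{j\neq i}\pi^{ij}_\beta$ is at most $\Delta u_{i,\beta}$, with equality in $\Omega_1$. The measures $\Delta u_{i,\beta}$ are nonnegative and locally bounded. So, along a subsequence, $\pi^{ij}_\beta\rightharpoonup\pi^{ij}$. Dividing by $\beta$, we see that $u_i(x)u_j(y)=0$ for almost all $x,y\in\Omega$ with $|x-y|<1$.

Let $S_i$ be the closure of the essential support of $u_i$. These sets are at mutual distance at least $1$. The marginals of $\pi^{ij}$ are bounded by $\Delta u_i$ and $\Delta u_j$, and $|x-y|\leq1$ on its support. Hence $\pi=\sum_{i\neq j}\pi^{ij}$ is a symmetric measure concentrated on $\Kah$.

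If $x$ lies in a compact subset of $\Omega_1$ and $|x-y|\leq1$, then $y$ lies in a compact subset of $\Omega$. So no mass is lost in the limit, and $\mu_i=\Delta u_i$ in $\Omega_1$. In particular $u_i$ is harmonic in $\{x\in\Omega_1:\dist(x,E_i)>1\}$. By \eqref{eq:barrier}, it is locally Lipschitz in $\Omega_1$. This proves (B1) and (B3) in $\Omega_1$.

For (B2), note that $\Delta u_i(B_s(z))\leq Cs^{n-1}\sup_{B_{2s}(z)}u_i$, and that $\Delta u_i$ is supported where $u_i=0$. The supremum is $O(s)$ at the zeros of $u_i$, and $O(s^2)$ at pinched points. So the configuration is balanced in $\Omega_1$ with exponent $1$, and $\omega_i=\{u_i>0\}$ there. If $\dist(x,\partial\Omega)>2$, all the partners of $x$ lie in $\Omega_1$. The result follows from Theorem \ref{thm:general}.
\end{proof}

\section{Optimal partition problems. Proof of Theorem \ref{thm:main2}}\label{sec:partition}

\begin{lemma}\label{lem:existence}
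Problem \eqref{eq:partition} has a solution, and every solution is contained in a saturated one.
\end{lemma}

\begin{proof}
Take a minimizing sequence. Along a subsequence, the first $k_i$ eigenfunctions of the $i$-th set converge weakly in $H^1_0(\Omega)$ and strongly in $L^2$. Let $S_i$ be the union of the supports of their limits. These sets are at mutual distance at least $1$.

For $i=1,\ldots,m$ in turn, define $D_i=\{x\in\Omega:\dist(x,E_i)>1\}$ and then replace $S_i$ by $\overline D_i$. Each point outside $D_i$ lies in the closure of a ball in which the $i$-th limit functions vanish almost everywhere. So their quasi-continuous representatives vanish quasi-everywhere outside $D_i$, and they belong to $H^1_0(D_i)$. By lower semicontinuity, $(D_1,\ldots,D_m)$ is optimal.

This partition is saturated. Indeed, the later replacements only enlarge $E_i$, and they keep it at distance at least $1$ from the open set $D_i$. The same procedure can be started from any solution, and it does not increase the eigenvalues.
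\end{proof}

Fix a saturated solution and put $S_i=\overline D_i$ and $\lambda_i=\lambda_{k_i}(D_i)$. To obtain (B2) and (B3) we combine two kinds of variations. Deformations by vector fields give (B3). Erosions give (B2), and they show that pinched parts of a cell carry no flux.

Let us fix $i$ and drop it from the notation. The complement of $D$ is a union of closed balls of a fixed radius $\rho$. Let $d=\dist(\cdot,\R^N\setminus D)$, and let $\tilde d+\rho$ be the distance from the set of centers of these balls. Then $d=\tilde d^+$. Near $\partial D$ the function $\tilde d$ is Lipschitz and semiconcave, with $|\nabla\tilde d|=1$ almost everywhere. Thus $\Delta\tilde d$ is a measure with $|\Delta\tilde d|(B_s)\leq Cs^n$. For a smooth $\zeta$ supported near $\partial D$,
$$
\frac1t\int_{\{0<d<t\}}\zeta=-\int\min\{d/t,1\}\,\dive(\zeta\nabla\tilde d).
$$
By dominated convergence, the measures $t^{-1}\mathbf 1_{\{0<d<t\}}\,dx$ converge weakly as $t\to0$. Their limit is a measure $\sigma$ on $\partial D$ with $\sigma(B_s)\leq Cs^n$.

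Choose orthonormal eigenfunctions $u_1,\ldots,u_k$ corresponding to $\lambda_1(D),\ldots,\lambda_k(D)$. Let $V$ be the span of those whose eigenvalue equals $\lambda=\lambda_k(D)$. By \eqref{eq:barrier}, the $u_l$ are Lipschitz in $\R^N$. So the function
$$
G(z)=\limsup_{D\ni w\to z}\ \frac1{d(w)^2}\sum_{l=1}^ku_l(w)^2,\qquad z\in\overline D,
$$
is bounded and upper semicontinuous. If $z$ is pinched for $\overline D$, then $|u_l|\leq Cs^2$ in $B_{2s}(z)$, and \eqref{eq:barrier} gives $G\leq Cs^2$ in $B_s(z)$. Consequently,
\begin{equation}\label{eq:sigma}
\text{the measure $G\sigma$ satisfies both bounds in (B2) at every point of $\R^N$.}
\end{equation}

\begin{lemma}\label{lem:variation}
Let $X\in C^\infty_c(\Omega;\R^N)$ and let $\zeta\in C^\infty(\R^N)$ be positive. Put $D^t=({\rm Id}+tX)(\{d>t\zeta\})$. Then, as $t\to0^+$,
$$
\lambda_k(D^t)\leq\lambda+t\Big(\max_{u\in V,\ \|u\|_{L^2}=1}\big(-\Tah_\lambda(u;X)\big)+32\int\zeta G\,d\sigma\Big)+o(t).
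$$
\end{lemma}

\begin{proof}
Let $\vartheta=\min\{1,(d/(t\zeta)-1)^+\}$, and let $u=\sum_lc_lu_l$ with $|c|=1$. Then $\vartheta u\in H^1_0(\{d>t\zeta\})$. The layer $\{0<d<2t\zeta\}$ has measure $O(t)$, and $|u|\leq Ct$ in it. Hence $\int\vartheta^2u^2=1+O(t^3)$ and
$$
\int|\nabla(\vartheta u)|^2=\int|\nabla\vartheta|^2u^2-\int\vartheta^2u\Delta u=\int|\nabla\vartheta|^2u^2+\sum_l\lambda_l(D)c_l^2+O(t^3).
$$
For small $t$ we have $|\nabla\vartheta|\leq2/(t\zeta)$. By the upper semicontinuity of $G$,
$$
\int|\nabla\vartheta|^2u^2\leq16\int_{\{0<d<2t\zeta\}}G\leq32\,t\int\zeta G\,d\sigma+o(t).
$$
Put $\lambda(c)=\sum_l\lambda_l(D)c_l^2$. Since $\vartheta u\to u$ in $H^1$, composition with $({\rm Id}+tX)^{-1}$ changes the Rayleigh quotient by $-t\,\Tah_{\lambda(c)}(u;X)+o(t)$, uniformly in $c$. We now take the maximum over $c$ and apply the min-max principle. As $t\to0$, the maximizing $u$ approach $V$, and the result follows.
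\end{proof}

\begin{prop}\label{prop:multiplier}
There are vectors $U_i$ of elements of $V_i$, with $\int|U_i|^2=1$, and a measure $\pi$, which form a balanced configuration in $\Omega$ with exponent $2$. Moreover, (B2) holds at every point of $\R^N$.
\end{prop}

\begin{proof}
Take fields $X_i$ and positive functions $\zeta_i$ as in Lemma \ref{lem:variation}. For $(x,y)\in\Kah\cap(S_i\times S_j)$, put
$$
\ell(x,y)=\zeta_i(x)-X_i(x)\cdot(y-x)+\zeta_j(y)-X_j(y)\cdot(x-y).
$$
Suppose that $\ell>0$ on $\Kah$. We claim that the sets $D_i^t$ are admissible for small $t$. Indeed, if $d_i(x)>t\zeta_i(x)$ and $d_j(y)>t\zeta_j(y)$, then $|x-y|\geq1+t\zeta_i(x)+t\zeta_j(y)$. After the deformation, the distance is at least
$$
|x-y|+t\,\big(X_j(y)-X_i(x)\big)\cdot\frac{y-x}{|y-x|}.
$$
This is at least $1$ for pairs near $\Kah$, because $\ell>0$. For the other pairs it is at least $1$ by compactness.

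Let $Q=(Q_1,\ldots,Q_m)$, where $Q_i$ is a nonnegative symmetric operator on $V_i$ with trace $1$. If $Q_i$ has eigenvalues $q_l$ and orthonormal eigenvectors $v_l$, put $U_i=(\sqrt{q_l}\,v_l)_l$. Define
$$
J_Q(X,\zeta)=\sum_i\Big(-\Tah_{\lambda_i}(U_i;X_i)+32\int\zeta_iG_i\,d\sigma_i\Big).
$$
This is affine in $Q$ and linear in $(X,\zeta)$. By optimality and Lemma \ref{lem:variation}, we have $\max_QJ_Q\geq0$ on the convex cone where all $\zeta_i>0$ and $\ell>0$. The set of all $Q$ is compact and convex. So, by the minimax theorem, there is a single $Q$ such that $J_Q\geq0$ on this cone.

It follows that the open convex set
$$
\big\{\big(J_Q(X,\zeta)+\tau,\ \ell-\theta\big):\ \zeta_i>0,\ \tau>0,\ \theta\in C(\Kah),\ \theta>0\big\}\subset\R\times C(\Kah)
$$
does not contain the origin. By the Hahn--Banach theorem, there are $c\geq0$ and a measure $\pi\geq0$ on $\Kah$, not both zero, such that $cJ_Q\geq\int\ell\,d\pi$ for all $X$ and all positive $\zeta$. The choice $X=0$, $\zeta_i=1$ shows that $c>0$. Since $\ell$ is symmetric, we may take $\pi$ symmetric. After normalizing $\pi$, we obtain
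$$
J_Q(X,\zeta)\geq\sum_i\int_{S_i\times\R^N}\big(\zeta_i(x)-X_i(x)\cdot(y-x)\big)\,d\pi .
$$
Letting $\zeta\to0$ and using both $X$ and $-X$ gives (B3). Taking $X=0$ gives $\mu_i\leq32\,G_i\sigma_i$, so (B2) follows from \eqref{eq:sigma}. Finally, (B1) holds because the partition is saturated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The alternatives $(i)$--$(iii)$ follow from Lemma \ref{lem:existence}, Proposition \ref{prop:multiplier} and Theorem \ref{thm:general}. If $k_i=1$, then $V_i$ is spanned by the chosen first eigenfunction, which we may take to be nonnegative.

Let $\Omega$ be convex, and let $x_0\in\Gamma_i$ be a good point whose partner $y_0\in S_j$ lies on $\partial\Omega$. Since (B2) holds near $y_0$, Lemma \ref{lem:secondball} applies to a ball lying beyond a supporting hyperplane of $\Omega$ at $y_0$. It shows that $x_0-y_0$ is an exterior normal to $\Omega$. This is impossible, because $x_0\in\Omega$. So the partners of good points lie in $\Omega$, and all good points are regular.
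\end{proof}

\subsection{Further remarks}

Singular points do occur in balanced configurations. Take three plane sectors of opening $2\pi/3$, and translate them along their bisectors until the facing sides are at distance $1$. On each of them take the positive harmonic function, homogeneous of degree $3/2$, with the same normalization. This configuration is balanced, and its product with $\R^{N-2}$ has edges of dimension $N-2$.

We expect $N-2$ to be the optimal bound in Theorems \ref{thm:main1} and \ref{thm:main2}, but our method does not reach it. Our results also say nothing about the size of the set of cusps. When $k_i\geq2$, they do not cover the components of $D_i$ on which $U_i$ vanishes identically.

\end{document}
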